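\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb}

\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbQ}{{\mathbb{Q}}}
\newcommand{\bbN}{{\mathbb{N}}}
\newcommand{\bbP}{{\mathbb{P}}}
\newcommand{\bbE}{{\mathbb{E}}}
\newcommand{\cD}{{\mathcal{D}}}
\newcommand{\cV}{{\mathcal{V}}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\dv}{\operatorname{div}}

\numberwithin{equation}{section}

\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Thm}[equation]{Theorem}

\title
    [On Pluricanonical Embeddings]
    {Poincar\' e Series and Pluricanonical Embeddings of Compact Quotients of Bounded Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X=\Gamma\backslash \cD$ be a smooth compact quotient of a bounded symmetric domain of dimension $n\ge 2$.
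We prove that $mK_X$ is very ample as soon as $m$ exceeds a constant which depends only on the rank of $\cD$, and
also as soon as $m\ge 18\log_2 n$. Nothing is assumed about the lattice $\Gamma$ except that it is torsion free and
cocompact. For smooth compact quotients of arbitrary bounded domains we obtain the bound $m\ge 4n+4$. The embeddings
are given by Poincar\' e series attached to products of square--integrable forms which vanish on an orbit of $\Gamma$
except at one point.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cD\subset \bbC^n$ be a bounded domain, and let $\Gamma\subset \Aut(\cD)$ be a discrete subgroup which acts freely
with compact quotient $X=\Gamma\backslash \cD$. The sections of $mK_X$ are the automorphic forms of weight $m$ for
$\Gamma$. It is classical that, for large $m$, Poincar\' e series of weight $m$ embed $X$ into a projective space (see
\cite{kollar}, Chapter 5). For quotients of $\bbC^n$, the theorem of Lefschetz says much more: the third power of an
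ample line bundle is very ample, whatever the lattice and the dimension are. It is natural to ask how large $m$ must be
for quotients of $\cD$, and in particular whether it has to grow with $n$.

Two kinds of answers are known. The estimates of Hwang and To \cite{ht}, Yeung \cite{yeung}, and Wu \cite{wu} involve
the injectivity radius of $X$ or related invariants of $\Gamma$. They are strong for deep subgroups of a given lattice,
but they are not uniform in $\Gamma$. Uniform estimates come from general results on adjoint linear systems
(\cite{as}, \cite{helmke}, \cite{han}). The best of these is the recent proof of Fujita's freeness conjecture
\cite{oai}, which shows that $(n+2)K_X$ is globally generated. Together with Castelnuovo--Mumford regularity
(\cite{laz}, Example 1.8.23), it gives very ampleness for $m$ of order $n^2$. In this paper we replace $n^2$ by $\log n$
for symmetric domains, and we remove the dependence on $n$ altogether when the rank is fixed.

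The argument has a geometric part (Sections \ref{val}, \ref{lc}, \ref{deg}) and an automorphic part (Sections
\ref{ps}, \ref{app}). They are connected by the following notion. We abbreviate ``log canonical'' to lc.

\begin{Def}\label{int-1} Let $t>0$ be rational. A point $x\in X$ is cut out by $tK_X$ if there is an effective
$\bbQ$--divisor $\Delta\sim_{\bbQ} tK_X$ such that $(X, \Delta)$ is lc at $x$ and $\{x\}$ is an lc center of
$(X, \Delta)$.
\end{Def}

By the Nadel vanishing theorem, such a divisor produces a section which does not vanish at $x$. On a general variety
it says nothing about tangent vectors. On a quotient of a bounded domain we can solve the $\overline\partial$--equation
on $\cD$ instead, multiply the solutions by each other and by the coordinates, and sum over $\Gamma$. In Section
\ref{ps} this leads to the following result (see Proposition \ref{ps-3}):

\begin{Prop}\label{int-2} Assume that every point of $X$ is cut out by $tK_X$ for some $t<m_0-1$, where $m_0$ is an
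integer. Then $mK_X$ is very ample for all $m\ge 2m_0$.
\end{Prop}

To cut out a point cheaply, we need to know that subvarieties have large degree. In Section \ref{deg} we write the
Chern forms of a symmetric domain as Gaussian averages over the isotropy algebra. The integrality of Chern numbers then
gives the following estimate (see Theorem \ref{deg-4}), whose proof does not use the classification of domains:

\begin{Thm}\label{int-3} Assume that $\cD$ is symmetric. Then $K_X^k\cdot V\ge (k/4)^k$ for every subvariety
$V\subset X$ of dimension $k\ge 1$.
\end{Thm}

Only the number $4$ can be improved here, since a product of $k$ curves of genus two has canonical degree $2^kk!$.
In Section \ref{lc} we show that an estimate of this shape allows us to halve the dimension of an lc center at a
bounded cost, no matter how singular the center is (see Proposition \ref{lc-1}). The proof minimizes a finite level
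version of the $H$--invariant from the theory of K\" ahler--Ricci solitons (\cite{ds}, \cite{hl}) over valuations. To
the best of our recollection, such a minimization is also the idea behind \cite{oai}, and we do not claim the method as
ours. We need a numerical statement for pairs, so we give a complete proof.

These results are combined in Section \ref{app}. The main result is the following (see Theorems \ref{app-2} and
\ref{app-3}):

\begin{Thm}\label{int-4} Let $\cD$ be a bounded symmetric domain of dimension $n\ge 2$ and rank $r$, with $\ell\le r$
irreducible factors. Let $\Gamma\subset \Aut(\cD)$ be any torsion free cocompact lattice. Then $mK_X$ is very ample
for every integer
$$
m\ge \min\left\{18\lfloor \log_2 n\rfloor, \ \ 460\, \ell \log_2(2r)\right\}.
$$
\end{Thm}

The lattice need not be arithmetic, neat, or irreducible, and it may permute the factors of $\cD$. If we drop
Theorem \ref{int-3} from the argument, we still get a linear bound (see Theorem \ref{app-4}):

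\begin{Thm}\label{int-5} Let $\cD$ be any bounded domain. Then $mK_X$ is very ample for all $m\ge 4n+4$.
\end{Thm}

\vskip .2in
Thus, for symmetric domains of any fixed rank, the weight does not have to grow with the dimension. We do not prove
that one absolute constant works for all ranks at once, and we do not know whether the logarithm is needed. We have not
tried to optimize the numerical constants.

\section{Preliminaries on Valuations}\label{val}

In this section and the next one, $X$ is any smooth complex projective variety and $x\in X$ is a closed point.
Subvarieties are closed and irreducible, and $0\in\bbN$.

Let $\mu: Y\longrightarrow X$ be a birational morphism with $Y$ smooth and projective, and let $E=\sum E_i$ be a simple
normal crossing divisor on $Y$. A stratum $T$ is a component of an intersection $E_1\cap\dots\cap E_l$; we allow
$T=Y$. Weights $\omega_1, \ldots, \omega_l\ge 0$ determine a monomial valuation $v$ at the generic point of $T$, with
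$v(E_i)=\omega_i$. Valuations which arise in this way are called quasi--monomial. The log discrepancy of $v$ is
$$
A(v)=\sum_{i=1}^l \omega_i\left(1+\ord_{E_i}K_{Y/X}\right).
$$
For a divisor $\Delta$ on $X$ we put $A_\Delta(v)=A(v)-v(\Delta)$. Let $\cV_x$ be the set of quasi--monomial valuations
whose center on $X$, viewed as a subvariety, contains $x$. It includes the trivial valuation. The pair $(X, \Delta)$ is
lc at $x$ if and only if $A_\Delta\ge 0$ on $\cV_x$.

We use the following standard facts (\cite{jm}, Sections 3--5):

\begin{itemize}
\item[(V-1)] Given $(Y, E)$, the members of $\cV_x$ which are monomial for $(Y, E)$ form a finite union of cones
$\Sigma_x(Y, E)$, one for each stratum meeting $\mu^{-1}(x)$. Every $v\in \cV_x$ has a retraction
$v'\in \Sigma_x(Y, E)$ with $v'(E_i)=v(E_i)$ for all $i$ and $A(v')\le A(v)$. Equality holds only if $v'=v$.
\item[(V-2)] Every quasi--monomial valuation is monomial, with positive weights which are linearly independent over
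$\bbQ$, on a model $(Y, E)$ which can be taken to be a log resolution of any given divisor.
\end{itemize}

We also need the summation formula for multiplier ideals (\cite{takagi}, \cite{jow}):
\begin{equation}\label{val-1}
\mathcal J\left((\mathfrak a_1+\dots+\mathfrak a_N)^\tau\right)=
\sum_{\substack{\tau_1+\dots+\tau_N=\tau\\ \tau_i\ge 0}}
\mathcal J\left(\mathfrak a_1^{\tau_1}\cdots \mathfrak a_N^{\tau_N}\right).
\end{equation}
It provides a substitute for the sum of two valuations. This use of (\ref{val-1}) is due to Xu and Zhuang \cite{xz}.

\begin{Lem}\label{val-2} Let $v, w\in \cV_x$, and let $f_1, \ldots, f_N\in \mathcal O_{X, x}$ be non--zero. Then there
exists $u\in \cV_x$ such that
$$
A(u)\le A(v)+A(w), \ \ \text{and} \ \ u(f_i)\ge v(f_i)+w(f_i) \ \ \text{for all $i$.}
$$
\end{Lem}
\begin{proof} We discard all $i$ with $v(f_i)+w(f_i)=0$. If nothing is left, we take the trivial valuation. Otherwise,
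choose rational numbers $0<c_i\le v(f_i)+w(f_i)$ and an integer $q>0$ such that all $q/c_i$ are integers. Let
$\mathfrak c$ be the ideal generated by the functions $f_i^{q/c_i}$. It vanishes at $x$.

Let $\tau<\lct_x(\mathfrak c)$. Since $\mathcal O_{X, x}$ is local, one of the summands in (\ref{val-1}) is trivial at
$x$. So, there are $\tau_i\ge 0$ with sum $\tau$ such that $\sum \tau_i (q/c_i)\dv f_i$ is klt at $x$. We evaluate $v$
and $w$ on this divisor and add the results. This gives $q\tau\le A(v)+A(w)$. Now let $F$ be a divisor over $X$ which
computes $\lct_x(\mathfrak c)$, and put $u=q\ord_F/\ord_F(\mathfrak c)$. Then $u(f_i)\ge c_i$ and
$A(u)=q\lct_x(\mathfrak c)\le A(v)+A(w)$.

By (V-1), we may assume that $u\in \Sigma_x(Y, E)$ for a fixed log resolution of $\sum \dv f_i$. The sublevel sets of
$A$ in $\Sigma_x(Y, E)$ are compact. It remains to let $c_i\to v(f_i)+w(f_i)$.
\end{proof}

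\vskip .2in
Next, we record two elementary estimates. For a finite set $P\subset \bbN^k$ we put
$\rho(P)=\left(k!\cdot \#P\right)^{1/k}$, and for $\beta\in \bbN^k$ we put $|\beta|=\sum \beta_i$.

\begin{Lem}\label{val-3} Let $P, Q\subset \bbN^k$ be finite and non--empty. Then we have the following:
\begin{itemize}
\item[(i)] $\rho\left(P+Q+\{0, 1\}^k\right)\ge \rho(P)+\rho(Q)$.
\item[(ii)] The average of $|\beta|$ over $P$ is at least $\frac{k}{k+1}\rho(P)-\frac k2$.
\end{itemize}
\end{Lem}
\begin{proof} The set $\widetilde P=P+[0, 1]^k$ has volume $\#P$, and
$\widetilde P+\widetilde Q=(P+Q+\{0, 1\}^k)+[0, 1]^k$. So, (i) is the Brunn--Minkowski inequality. Among subsets of the
positive orthant of volume $\#P$, the average of the sum of the coordinates is smallest for the simplex with side
$\rho(P)$, where it equals $\frac{k}{k+1}\rho(P)$. We apply this to $\widetilde P$ and obtain (ii).
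\end{proof}

\begin{Lem}\label{val-4} Let $k, \delta\ge 1$ be integers. The Hilbert function of a $k$--dimensional subvariety $Z$
of a projective space with $\deg Z\ge \delta$ satisfies $h_Z(j)\ge \delta\, (j-\delta)^k/k!$ for all $j\ge \delta$.
\end{Lem}
\begin{proof} A general projection maps $Z$ birationally onto a hypersurface in $\bbP^{k+1}$ of the same degree (if $Z$
is the whole space, we first enlarge that space). Hence $h_Z(j)\ge \sum_{i=0}^{\delta-1}\binom{j-i+k}{k}$.
\end{proof}

\section{On Certain Log Canonical Centers}\label{lc}

Let $\Delta$ be an effective $\bbQ$--divisor such that $(X, \Delta)$ is lc at $x$. We count $X$ itself among the lc
centers. There is an lc center through $x$ which is contained in all the others (\cite{kawamata}, Proposition 1.5).
We call it the minimal center. This section is devoted to the proof of the following proposition.

\begin{Prop}\label{lc-1} Let $W$ be the minimal center of $(X, \Delta)$ at $x$, and let $1\le k_0\le d=\dim W$. Let $L$
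be an ample line bundle and $t>0$ a rational number. Assume that
\begin{equation}\label{lc-2}
t\left(L^k\cdot V\right)^{1/k}>\frac{k+1}{k}\, d
\end{equation}
for every subvariety $V$ with $x\in V\subset W$ and $k=\dim V\ge k_0$. Then there exists an effective $\bbQ$--divisor
$D\sim_{\bbQ} tL$ such that $(X, \Delta+D)$ is lc at $x$ and its minimal center has dimension less than $k_0$.
\end{Prop}

Replacing $(L, t)$ by $(aL, t/a)$, we may assume that $L$ is very ample. By a frame of level $m\ge 1$ we mean a tuple
$s=(s_j)$ in $H^0(X, mL)$ whose restriction to $W$ is a basis of the image of
$H^0(X, mL)\longrightarrow H^0(W, mL)$. It has $h_W(m)$ members. For $v\in \cV_x$, we let
$$
\Phi(s, v)=A_\Delta(v)+\log \sum_j e^{-t v(s_j)/m}.
$$
Let $F(m)$ be the infimum of $\Phi$ over all frames of level $m$ and all $v\in\cV_x$. A pair $(s, v)$ with
$\Phi(s, v)=F(m)$ is called minimal.

\begin{Lem}\label{lc-3} Minimal pairs exist, and $0\le F(m)\le \log h_W(m)$.
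\end{Lem}
\begin{proof} Some member of a frame does not vanish at $x$. Hence $\Phi(s, v)\ge A_\Delta(v)\ge 0$. The trivial
valuation gives the upper bound.

Fix $s$, and let $(Y, E)$ be a log resolution of $\Delta+\sum \dv s_j$. By (V-1), it is enough to minimize over
$\Sigma_x(Y, E)$. A ray on which $A_\Delta$ vanishes is spanned by a divisor whose center contains $W$, so that all
$s_j$ have order zero along it. Therefore $\Phi$ does not depend on the corresponding weight. As a function of the
remaining weights it is continuous and proper, since $\Phi\ge A_\Delta$. So, the minimum over $v$ is attained.

This minimum depends only on the collection of strata which meet $\mu^{-1}(x)$, and on the numbers
$A_\Delta(\ord_{E_i})$ and $\ord_{E_i}(s_j)$. The frames of level $m$ form an algebraic variety. By resolution over
generic points and noetherian induction, it is a finite union of locally closed sets on each of which these data can be
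taken to be constant. Thus, only finitely many minima occur.
\end{proof}

\vskip .2in
To a minimal pair we attach the probabilities and the effective real divisor
$$
\theta_j=\frac{e^{-tv(s_j)/m}}{\sum_i e^{-tv(s_i)/m}}, \ \ \ \ D(s, v)=\frac tm\sum_j \theta_j \dv s_j.
$$

\begin{Lem}\label{lc-4} Let $(s, v)$ be minimal, and let $Z$ be the center of $v$. Then we have the following:
\begin{itemize}
\item[(i)] $A_\Delta(v)=v(D(s, v))$, and $(X, \Delta+D(s, v))$ is lc at $x$.
\item[(ii)] There is an effective $\bbQ$--divisor $D\sim_\bbQ tL$ such that $(X, \Delta+D)$ is lc at $x$ and has $Z$
as an lc center.
\end{itemize}
\end{Lem}
\begin{proof} The equality in (i) says that the derivative of $c\longmapsto \Phi(s, cv)$ vanishes at $c=1$. Let
$w\in \cV_x$ and $\epsilon>0$. We apply Lemma \ref{val-2} to $v$, $\epsilon w$, and the local equations of all $s_j$
and of all components of $\Delta$. The resulting valuation $u$ satisfies
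$$
F(m)\le \Phi(s, u)\le A_\Delta(v)+\epsilon A_\Delta(w)+\log\sum_j e^{-t(v(s_j)+\epsilon w(s_j))/m}.
$$
The right--hand side equals $F(m)$ at $\epsilon=0$. Its derivative there, which is $A_\Delta(w)-w(D(s, v))$, is
therefore non--negative. This proves (i).

Take a log resolution of $\Delta+\sum \dv s_j$. By (i) and (V-1), $v$ is monomial on it, and the components $E_i$ with
$v(E_i)>0$ have log discrepancy zero for $\Delta+D(s, v)$. These equalities, and the condition of being lc at $x$, form
a finite system of rational linear equalities and inequalities for the probability vector $(\theta_j)$. Such a system
has a rational solution if it has a real one. This proves (ii).
\end{proof}

\vskip .2in
Now, we choose a convenient minimal pair $(s, v)$. Put $\lambda=\max_j v(s_j)$. We may assume that every section
vanishing on $W$ has value greater than $\lambda$. Indeed, there is nothing to do if $W=X$. Otherwise, we apply Lemma
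\ref{val-2} to $v$ and a large multiple of a divisorial valuation with center $W$ and $A_\Delta=0$. This time we also
include local generators of the ideal of $W$ among the functions $f_i$. The new pair is minimal, and the values of the
$s_j$ have not increased, since otherwise $\Phi$ would have dropped.

Conversely, a section $\sigma$ of $mL$ which does not vanish on $W$ has $v(\sigma)\le \lambda$. For it can replace one
of the $s_j$ in the frame, and $v(\sigma)>\lambda$ would again lower $\Phi$. The same holds for sections of $m'L$ with
$m'\le m$, as we see by multiplying by a section which does not vanish at $x$. Thus
\begin{equation}\label{lc-5}
v(\sigma)>\lambda \iff \sigma|_W=0, \ \ \ \ \sigma\in H^0(X, m'L), \ \ m'\le m.
\end{equation}

By (V-2), $v$ is monomial along a stratum $T$ of a log resolution $\mu: Y\longrightarrow X$ of $\Delta$, with positive
and $\bbQ$--independent weights $\omega=(\omega_1, \ldots, \omega_l)$. We have $\mu(T)=Z$. Let $u_1, \ldots, u_l$ be
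local equations of the components $E_i\supset T$. For $a\in \bbN^l$, a section $\sigma$ of $m'L$ with
$v(\sigma)\ge \langle \omega, a\rangle$ has a well--defined coefficient of $u^a$, which is a section of
$(m'\mu^*L-\sum a_iE_i)|_T$. It vanishes exactly when $v(\sigma)>\langle \omega, a\rangle$. Let $G_a(m')$ be the space
of these coefficients. From now on, $a$ ranges over the finite set where $\langle \omega, a\rangle\le \lambda$.

By (\ref{lc-5}), if we choose bases of all spaces $G_a(m')$ and lift them to sections, we obtain a frame of level $m'$.
For $m'=m$, any such frame forms a minimal pair with $v$, since a basis adapted to a filtration has the largest
possible values. We put
$$
S(m')=\sum_a e^{-t\langle \omega, a\rangle/m}\dim G_a(m'), \ \ \ \ \theta_a=e^{-t\langle \omega, a\rangle/m}/S(m).
$$
Then $F(m)=A_\Delta(v)+\log S(m)$. Since $t/m\le t/m'$, we also have $F(m')\le A_\Delta(v)+\log S(m')$. Hence
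\begin{equation}\label{lc-6}
S(m)/S(m')\le e^{F(m)-F(m')}.
\end{equation}

Assume that $k=\dim Z\ge 1$. Let $T^0\subset T$ be the dense open set of points $y$ which lie on no other component of
$E$, and such that $Z$ is smooth at $\mu(y)$ and $T\longrightarrow Z$ is smooth at $y$. For $y\in T^0$ we choose local
coordinates $(u, z, z')$ on $Y$, where $z=(z_1, \ldots, z_k)$ are pulled back from functions on $X$ which restrict to
coordinates on $Z$ centered at $\mu(y)$. We write $o_y$ for the order of vanishing on $T$ along the fiber $\{z=0\}$.
For a subspace $G\subset G_a(m)$, we let $o_y(G)$ be the minimum of $o_y$ on $G$.

\begin{Lem}\label{lc-7} There exists $y\in T^0$ such that
\begin{equation}\label{lc-8}
\sum_a \theta_a\sum_{i=1}^{\dim G_a(m)} o_y(G_a^i)\le \frac{km}{t}
\end{equation}
for every choice of complete flags $G_a(m)=G_a^1\supset G_a^2\supset\cdots$.
\end{Lem}
\begin{proof} Assume first that (\ref{lc-8}) fails for a point $y$ and some flags. Choose bases whose $i$--th members
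lie in $G_a^i$, and lift them to a frame $s'$. Let $v_\epsilon$ be the monomial valuation along $\{u=z=0\}$ with weights
$\omega$ for $u$ and $\epsilon$ for each $z_i$. Then $A_\Delta(v_\epsilon)=A_\Delta(v)+k\epsilon$. For small
$\epsilon>0$, the difference $v_\epsilon(s'_j)-v(s'_j)$ is $\epsilon$ times the order $o_y$ of the leading coefficient
of $s'_j$. Since $A_\Delta(v)=v(D(s', v))$, we get $A_\Delta(v_\epsilon)<v_\epsilon(D(s', v))$. So,
$(X, \Delta+D(s', v))$ is not lc at $\mu(y)$.

Let $\mathcal F$ be the product of the flag varieties of the spaces $G_a(m)$. The set $I\subset T^0\times \mathcal F$
where (\ref{lc-8}) fails is constructible. If the lemma is false, then $I$ maps onto $T^0$, and its closure
$\overline I\subset T\times\mathcal F$ maps onto $T$. So, there is a smooth pointed curve $(C, c_0)$ and a morphism
$C\longrightarrow \overline I$, with first component $c\longmapsto y(c)$, which sends the general point into $I$ and
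satisfies $\mu(y(c_0))=x$.

After shrinking $C$ around $c_0$, we can choose the bases and the frames $s'(c)$ algebraically in $c$. For general $c$,
the pair $(X, \Delta+D(s'(c), v))$ is not lc at $\mu(y(c))$. The log canonical threshold at a special member of a
family is at most the one at the general member (\cite{laz}, Section 9.5.D; real coefficients may first be decreased
slightly to rational ones). Hence $(X, \Delta+D(s'(c_0), v))$ is not lc at $x$. But $(s'(c_0), v)$ is minimal, and this
contradicts Lemma \ref{lc-4} (i).
\end{proof}

\begin{Lem}\label{lc-9} Assume that $k=\dim Z\ge 1$ and $1\le m'<m-k$. Put
$b=\left(k!\, h_Z(m-m'-k)\right)^{1/k}$. Then
$$
e^{F(m)-F(m')}\ge 1+\frac{k}{k+1}\cdot\frac{b}{m/t+1/2}.
$$
\end{Lem}
\begin{proof} Let $y$ be given by Lemma \ref{lc-7}. We trivialize $L$ near $\mu(y)$ and expand the members of
$G_a(m')$ at $y$ as power series in $(z, z')$. We order the monomials $z^\beta z'^{\gamma}$ first by $|\beta|$, then by
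$|\gamma|$, and then lexicographically. Let $P_{a, \gamma}(m')\subset\bbN^k$ be the set of all $\beta$ such that
$z^\beta z'^\gamma$ is the lowest monomial of a member of $G_a(m')$. Then
$\dim G_a(m')=\sum_\gamma \#P_{a, \gamma}(m')$. We use the same notation at level $m$.

We give the index $(a, \gamma)$ the probability $\theta_a\cdot \#P_{a, \gamma}(m)$, write $\bbE$ for the mean value,
and put $\rho=\rho(P_{a, \gamma}(m))$. We apply (\ref{lc-8}) to the flags defined by the order of lowest monomials. It
says that the mean value of $|\beta|$ is at most $km/t$. By Lemma \ref{val-3} (ii), we obtain
\begin{equation}\label{lc-10}
\bbE(\rho)\le (k+1)\left(m/t+1/2\right).
\end{equation}

The restriction to $T$ of a section of $jL$ depends on $z$ only. The lowest exponents of the non--zero restrictions
form a set $Q_j\subset \bbN^k$ with $h_Z(j)$ elements. Since $L$ is very ample, $Q_1$ contains $0$ and the standard
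basis vectors, and so $Q_k\supset\{0, 1\}^k$. Multiplying sections, we find that
$$
P_{a, \gamma}(m')+Q_{m-m'-k}+\{0, 1\}^k\subset P_{a, \gamma}(m).
$$
If $P_{a, \gamma}(m')\neq\emptyset$, then Lemma \ref{val-3} (i) gives $\rho(P_{a, \gamma}(m'))\le \rho-b$, and hence
$$
\frac{\#P_{a, \gamma}(m')}{\#P_{a, \gamma}(m)}\le \left(1-\frac b\rho\right)^k\le \frac{\rho}{\rho+kb}.
$$
The outer inequality is also true when $P_{a, \gamma}(m')$ is empty. Its right--hand side is concave in $\rho$. Thus
$$
\frac{S(m')}{S(m)}\le \bbE\left(\frac{\rho}{\rho+kb}\right)\le \frac{\bbE(\rho)}{\bbE(\rho)+kb}.
$$
Now, the lemma follows from (\ref{lc-6}) and (\ref{lc-10}).
\end{proof}

\vskip .2in
\begin{proof}[Proof of Proposition \ref{lc-1}] For $k_0\le k\le d$, let $\delta_k$ be the least degree of a
$k$--dimensional subvariety of $W$ through $x$. By (\ref{lc-2}), there exists $\eta>0$ such that
\begin{equation}\label{lc-11}
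1+\frac{k}{k+1}\, t\, \delta_k^{1/k}\frac{\eta}{1+\eta}>(1+\eta)^d, \ \ \ \ k_0\le k\le d.
\end{equation}
Put $m_i=\lceil (1+\eta)^i\rceil$. Since $0\le F(m)\le d\log m+O(1)$ by Lemma \ref{lc-3}, we have
\begin{equation}\label{lc-12}
\liminf_{i\to\infty} e^{F(m_i)-F(m_{i-1})}\le (1+\eta)^d.
\end{equation}

For each $i$ we choose a minimal pair of level $m_i$ as above, with center $Z_i\subset W$. Assume that
$\dim Z_i\ge k_0$ for all $i$. We apply Lemma \ref{lc-9} with $m=m_i$, $m'=m_{i-1}$, and $k=\dim Z_i$. By Lemma
\ref{val-4}, which is uniform in $Z_i$, we have $b\ge \delta_k^{1/k}(m_i-m_{i-1}-k-\delta_k)$ for large $i$. Also,
$(m_i-m_{i-1})/m_i\to \eta/(1+\eta)$. So, the lower limit in (\ref{lc-12}) is at least the smallest of the left--hand
sides in (\ref{lc-11}). This is a contradiction. Hence $\dim Z_i<k_0$ for some $i$, and Lemma \ref{lc-4} (ii) gives the
required divisor.
\end{proof}

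\section{On Degrees of Subvarieties}\label{deg}

In this section $\cD$ is a bounded symmetric domain and $X=\Gamma\backslash \cD$ is a smooth compact quotient.

Let $\mathfrak g_\bbC=\mathfrak k_\bbC\oplus\mathfrak p^+\oplus \mathfrak p^-$ be the usual decomposition of the
complexified Lie algebra of $\Aut(\cD)$. We identify $\mathfrak p^+$ with the holomorphic tangent space at the base
point. Let $B$ be the Killing form and $\tau$ the conjugation with respect to the compact real form. We use the inner
product $\langle a, b\rangle=-B(a, \tau b)$. Then $(\ad a)^*=-\ad(\tau a)$, and the Hilbert--Schmidt norm of $\ad a$ is
$|a|$. For $\xi\in\mathfrak k_\bbC$, we put $A_\xi=\ad \xi|_{\mathfrak p^+}$. We write $\bbE$ for the mean value over
a standard complex Gaussian vector $\xi\in \mathfrak k_\bbC$.

\begin{Lem}\label{deg-1} We have $\|A_\xi\|^2_{HS}\le |\xi|^2/2$, and $\bbE|A_\xi u|^2=|u|^2/2$ for all
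$u\in \mathfrak p^+$.
\end{Lem}
\begin{proof} The blocks of $\ad \xi$ on $\mathfrak p^+$ and on $\mathfrak p^-$ are, up to sign, transposes of each
other with respect to $B$. So, they have the same norm, and this gives the first claim. The only non--zero blocks of
$\ad u$ are $\mathfrak k_\bbC\longrightarrow \mathfrak p^+$ and $\mathfrak p^-\longrightarrow \mathfrak k_\bbC$. They
have the same norm for the same reason, and the square of the norm of the first one is $\bbE|A_\xi u|^2$.
\end{proof}

Let $(e_j)$ be an orthonormal basis of $\mathfrak p^+$. We define linear forms on $\mathfrak p^+$ and a semipositive
$(1, 1)$--form by
$$
\alpha_j(u)=\langle A_\xi u, e_j\rangle, \ \ \ \ \varpi_\xi=\frac{\sqrt{-1}}{2\pi}\sum_j \alpha_j\wedge\overline{\alpha}_j.
$$

\begin{Lem}\label{deg-2} At the base point, the $k$--th Chern form of the cotangent bundle is
$c_k=\bbE\left(\varpi_\xi^k\right)/k!$.
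\end{Lem}
\begin{proof} The curvature of the tangent bundle is $\Theta(u, \overline v)w=[[u, \tau v], w]$, for
$u, v, w\in\mathfrak p^+$. It is symmetric in $u$ and $w$, because $\mathfrak p^+$ is Abelian. The invariance of $B$
gives $\langle [w, \tau v], \xi\rangle=-\langle w, A_\xi v\rangle$. Therefore
$$
\Theta(u, \overline v)w=[[w, \tau v], u]=-\bbE\left(\langle w, A_\xi v\rangle A_\xi u\right).
$$
In other words, the matrix of $-\Theta$ is $\left(\bbE(\alpha_i\wedge\overline\alpha_j)\right)$. So, $c_k$ is the sum
of the principal $k\times k$ minors of this matrix, multiplied by $(\sqrt{-1}/2\pi)^k$. Since $1$--forms anticommute,
Wick's formula for Gaussian moments gives
$$
\bbE\Big(\bigwedge_{j\in J}\alpha_j\wedge\overline\alpha_j\Big)=
\det\left(\bbE(\alpha_i\wedge\overline\alpha_j)\right)_{i, j\in J}.
$$
We sum this over all sets $J$ with $k$ elements.
\end{proof}

By Lemmas \ref{deg-1} and \ref{deg-2}, $c_1$ is a constant multiple of the K\" ahler form. So, our metric is a multiple
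of the Bergman metric. It is invariant under the whole group $\Aut(\cD)$, and the forms $c_k$ descend to $X$.

\begin{Lem}\label{deg-3} On every complex subspace $U\subset\mathfrak p^+$ of dimension $k\ge 1$, we have
$0<c_k\le (4/k)^k c_1^k$.
\end{Lem}
\begin{proof} Let $H_\xi$ be the operator on $U$ which represents the Hermitian form $2|A_\xi u|^2$. Its mean value is
the identity by Lemma \ref{deg-1}. So, on $U$ we have
$$
c_k=\bbE(\det H_\xi)\, c_1^k/k!.
$$
The polynomial $\det H_\xi$ is non--negative. It is not identically zero, since an element of the center of
$\mathfrak k_\bbC$ acts on $\mathfrak p^+$ as the identity. Hence $c_k>0$.

The trace $q(\xi)$ of $H_\xi$ is a Hermitian form in $\xi$. By Lemma \ref{deg-1}, its eigenvalues $\lambda_i$ lie in
$[0, 1]$ and their sum is $k$. Consequently
$$
\bbE\left(e^{q/2}\right)=\prod_i (1-\lambda_i/2)^{-1}\le \prod_i 2^{\lambda_i}=2^k.
$$
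Since $\det H_\xi\le (q/k)^k\le (2/k)^k k!\, e^{q/2}$, we obtain $\bbE(\det H_\xi)\le (4/k)^k k!$.
\end{proof}

\begin{Thm}\label{deg-4} Every subvariety $V\subset X$ of dimension $k\ge 1$ satisfies $K_X^k\cdot V\ge (k/4)^k$.
\end{Thm}
\begin{proof} We integrate the inequalities of Lemma \ref{deg-3} over the smooth part of $V$. The integral of $c_k$ is
a Chern number of the cotangent bundle of $X$. It is a positive integer, and so it is at least one.
\end{proof}

\vskip .2in
When the rank is small, there is a better estimate for most values of $k$. Write
$\cD=\cD_1\times\dots\times \cD_\ell$ with irreducible factors. Let $n_i$, $r_i$, and $p_i$ be the dimension, the rank,
and the genus of $\cD_i$, and let $r=\sum r_i$. The genus is the Fano index of the compact dual. In terms of the root
multiplicities $a, b$ of $\cD_i$, we have $p_i=2+a(r_i-1)+b$ and $n_i=r_i(1+a(r_i-1)/2+b)$. In particular,
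$n_i\le r_ip_i$.

\begin{Lem}\label{deg-5} Let $V\subset X$ be a subvariety of dimension $k$. Let $p\ge k$ be a number such that
$\ell+\sum_{p_i<p} n_i\le k/2$. Then
$$
\left(K_X^k\cdot V\right)^{1/k}\ge \frac{\sqrt{kp}}{16\, r^{3/2}}.
$$
\end{Lem}
\begin{proof} The group $\Aut(\cD)$ has at most $2^\ell \ell!$ connected components, and
$2^\ell \ell!\le (2r)^{k/2}$. Let $X_0\longrightarrow X$ be the covering given by the intersection of $\Gamma$ with the
identity component, and let $V_0$ be a component of the preimage of $V$. We have $c_1(K_{X_0})=\sum p_ih_i$, where
$p_ih_i$ is the class of the canonical bundle of the $i$--th factor. The classes $h_i$ are nef, and $h_i^{n_i+1}=0$.

There are integers $0\le k_i\le n_i$ with sum $k$ such that $\prod h_i^{k_i}\cdot V_0>0$. By Lemma \ref{integral-1} in
the appendix, this number is at least $4^{-k}\prod_{k_i>0}p_i^{-1}$. Since $k_i!\le k_i^{k_i-1}$, we get
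$$
K_{X_0}^k\cdot V_0\ge \frac{k!}{4^k}\prod_{k_i>0}\frac{p_i^{k_i-1}}{k_i!}\ge
\left(\frac{k}{4e}\right)^k\prod_{k_i>0}\left(\frac{p_i}{k_i}\right)^{k_i-1}.
$$
Every quotient $p_i/k_i$ is at least $1/r$. Those with $p_i\ge p$ are at least $p/k\ge 1$, and by our assumption their
exponents add up to at least $k/2$. Therefore
$$
K_X^k\cdot V\ge (2r)^{-k/2}\left(\frac{k}{4er}\right)^k\left(\frac pk\right)^{k/2}.
$$
It remains to note that $4e\sqrt 2<16$.
\end{proof}

\section{On Interpolation by Poincar\' e Series}\label{ps}

In this section $\cD\subset\bbC^n$ is any bounded domain and $X=\Gamma\backslash\cD$ is a smooth compact quotient. The
Bergman kernel defines a metric of positive curvature on $K_X$. We use its curvature as a K\" ahler form on $X$, and we
lift both to $\cD$. The lifted K\" ahler metric is complete. By a form of weight $m$ we mean a holomorphic section of
$mK_\cD$. All norms refer to these metrics.

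The following lemma is classical (\cite{kollar}, Chapter 5). The idea of applying it to products of square--integrable
forms goes back to Gromov \cite{gromov} and Koll\' ar \cite{kollar}.

\begin{Lem}\label{ps-1} Let $f$ and $g$ be square--integrable forms of weights $m_1$ and $m_2$, and let $\varphi$ be a
polynomial on $\bbC^n$. Then the Poincar\' e series
$$
P(\varphi fg)=\sum_{\gamma\in\Gamma}\gamma^*(\varphi fg)
$$
converges locally uniformly, together with its derivatives, to a section of $(m_1+m_2)K_X$.
\end{Lem}
\begin{proof} Since $\cD$ is bounded, $\varphi fg$ is integrable. The translates of a small coordinate ball are
disjoint, so the series converges absolutely in $L^1$ on that ball. Now, we apply the mean value inequality and
Cauchy's estimates.
\end{proof}

\begin{Lem}\label{ps-2} Assume that $x\in X$ is cut out by $tK_X$, and let $\widetilde x\in \cD$ be a lift of $x$. Then,
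for every integer $m>t+1$, there exists a square--integrable form $f$ of weight $m$ such that
$$
f(\widetilde x)\neq 0, \ \ \text{and} \ \ f(\gamma \widetilde x)=0 \ \ \text{for all $\gamma\in\Gamma$, $\gamma\neq 1$.}
$$
\end{Lem}
\begin{proof} Let $\Delta$ be as in Definition \ref{int-1}, and write $N\Delta=\dv \sigma$ with
$\sigma\in H^0(X, NtK_X)$. Choose sections $\sigma_j$ of some $aK_X$ whose only common zero is $x$. We put
$$
\psi=\frac{1-\epsilon}{N}\log|\sigma|^2+\eta\log\sum_j|\sigma_j|^2,
$$
where $\eta>0$ satisfies $t+a\eta<m-1$, and $\epsilon>0$ is small compared with $\eta$. Since $(1-\epsilon)\Delta$ is
klt near $x$, the function $e^{-\psi}$ is locally integrable on a punctured neighborhood of $x$. It is not integrable at
$x$. Indeed, a divisor over $x$ with $A_\Delta=0$ has negative log discrepancy for $\psi$ when $\epsilon$ is small.
Moreover, $\psi$ is bounded above. The metric of $(m-1)K_X$ multiplied by $e^{-\psi}$ has curvature at least
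$m-1-t-a\eta$ times the K\" ahler form.

We lift $\psi$ to $\cD$. Let $f_0$ be a smooth section of $mK_\cD$ which is supported in a small neighborhood of
$\widetilde x$, and is holomorphic and non--zero near $\widetilde x$. Then $\overline\partial f_0$ is square--integrable
with the weight $e^{-\psi}$. We view it as an $(n, 1)$--form with values in $(m-1)K_\cD$. By the $L^2$--estimate on
complete K\" ahler manifolds (\cite{demailly}, Th\' eor\` eme 5.1), there is $f_1$ such that
$$
\overline\partial f_1=\overline\partial f_0, \ \ \ \ \int_\cD |f_1|^2e^{-\psi}<\infty.
$$
The section $f_1$ is holomorphic near every point of $\Gamma\widetilde x$, and $e^{-\psi}$ is not integrable at these
points. So, $f_1$ vanishes on $\Gamma\widetilde x$. We take $f=f_0-f_1$.
\end{proof}

\vskip .2in
We say that a form as in Lemma \ref{ps-2} is peaked at $\widetilde x$.

\begin{Prop}\label{ps-3} Assume that every point of $X$ is cut out by $tK_X$ for some $t<m_0-1$, where $m_0$ is an
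integer. Then $mK_X$ is very ample for all $m\ge 2m_0$.
\end{Prop}
\begin{proof} Write $m=m_1+m_2$ with $m_1, m_2\ge m_0$. Below, $f$ always has weight $m_1$ and $g$ has weight $m_2$.

Let $f$ and $g$ be peaked at $\widetilde x$. Then $\varphi fg$ vanishes to the second order at every other point of
$\Gamma \widetilde x$. So, $P(\varphi fg)$ and $\varphi fg$ have the same $1$--jet at $\widetilde x$. As $\varphi$
ranges over the affine functions, we obtain all $1$--jets. Hence $mK_X$ is globally generated and separates tangent
vectors.

Now let $x\neq y$, and let $g$ be peaked at a lift $\widetilde y$ of $y$. Assume first that $g$ vanishes at all lifts of
$x$. If $f$ is also peaked at $\widetilde y$, then $P(fg)$ vanishes at $x$ but not at $y$.

Otherwise, $g(\widetilde x)\neq 0$ for some lift $\widetilde x$ of $x$. Let $f$ be peaked at $\widetilde x$, and let
$\varphi$ be an affine function with $\varphi(\widetilde y)=0$ and $\varphi(\widetilde x)\neq 0$. Then $\varphi g$
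vanishes on the whole orbit $\Gamma\widetilde y$, while $\widetilde x$ is the only point of $\Gamma\widetilde x$ at
which $\varphi fg$ does not vanish. So, $P(\varphi fg)$ vanishes at $y$ but not at $x$.
\end{proof}

\section{Applications}\label{app}

We first assume that $\cD$ is symmetric, of dimension $n\ge 2$, and we use the notation of Section \ref{deg}. Put
$J=\lfloor\log_2 n\rfloor$. For $0\le j\le J$, let $\kappa_j$ be the minimum of $(K_X^k\cdot V)^{1/k}$ over all
subvarieties $V$ whose dimension $k$ satisfies $2^j\le k<2^{j+1}$.

\begin{Lem}\label{app-1} Let $t_0, \ldots, t_J$ be rational numbers such that
$$
t_j\kappa_j>(1+2^{-j})(2^{j+1}-1), \ \ \ \ 0\le j\le J.
$$
Then every point of $X$ is cut out by $tK_X$ for some $t\le \sum t_j$. The assumption holds for $t_0=5/2$, $t_1=5$, and
$t_j=9$ when $j\ge 2$.
\end{Lem}
\begin{proof} We start with $\Delta=0$ and let $j$ descend from $J$ to $0$. Before the $j$--th step, the minimal center
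has dimension $d\le 2^{j+1}-1$. If $d<2^j$, we do nothing. Otherwise, we apply Proposition \ref{lc-1} with $L=K_X$,
$t=t_j$, and $k_0=2^j$. After the last step the minimal center is a point.

The right--hand side of the assumption equals $2$ for $j=0$, and it is always less than $2^{j+1}+1$. Degrees are positive
integers, so Theorem \ref{deg-4} gives $\kappa_j\ge \max\{1, 2^{j-2}\}$. This proves the last claim.
\end{proof}

\begin{Thm}\label{app-2} Let $X$ be a smooth compact quotient of a bounded symmetric domain of dimension $n\ge 2$. Then
$mK_X$ is very ample for all $m\ge 18\lfloor \log_2n\rfloor$.
\end{Thm}
\begin{proof} The numbers in the last claim of Lemma \ref{app-1} add up to $9J-3/2$. So, Proposition \ref{ps-3} applies
with $m_0=9J$.
\end{proof}

\begin{Thm}\label{app-3} Assume in addition that the domain has rank $r$ and $\ell$ irreducible factors. Then $mK_X$ is
very ample for all $m\ge 460\, \ell\log_2(2r)$.
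\end{Thm}
\begin{proof} We call $j\in\{0, \ldots, J\}$ regular if none of the numbers $1, p_1, \ldots, p_\ell$ lies in the open
interval with endpoints $2^j/(4r)$ and $r^32^{j+1}$. The ratio of the endpoints is $8r^4$. So, at most
$4(\ell+1)\log_2(2r)$ indices are not regular. For them we take $t_j=9$.

Let $j$ be regular. Then $\ell\le r\le 2^j/4$. Since $n_i\le r_ip_i$, the factors with $p_i\le 2^j/(4r)$ have total
dimension at most $2^j/4<n$. So, there are other factors, and all of them have genus at least $r^32^{j+1}$. Let $p(j)$
be the least of these genera. Lemma \ref{deg-5} applies with $p=p(j)$ whenever $2^j\le k<2^{j+1}$. It gives
$$
\frac{2^{j+2}}{\kappa_j}\le 64\left(\frac{r^32^j}{p(j)}\right)^{1/2}.
$$
For each of the at most $\ell$ possible values of $p(j)$, the sum of the right--hand sides is bounded by the geometric
series $64\sum_{i\ge 1}2^{-i/2}<155$. So, for the regular indices we can choose rational $t_j>2^{j+2}/\kappa_j$ whose
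sum is at most $155\ell$.

Altogether, we have
$$
\sum_j t_j\le 155\ell+36(\ell+1)\log_2(2r)\le 227\, \ell\log_2(2r).
$$
By Lemma \ref{app-1}, Proposition \ref{ps-3} applies with $m_0=\lfloor\sum t_j\rfloor+2\le 229\, \ell\log_2(2r)$.
\end{proof}

\vskip .2in
Finally, we return to general domains.

\begin{Thm}\label{app-4} Let $X$ be a smooth compact quotient of a bounded domain in $\bbC^n$ by a discrete group acting
freely. Then $mK_X$ is very ample for all $m\ge 4n+4$.
\end{Thm}
\begin{proof} All canonical degrees are at least one. So, Proposition \ref{lc-1} applies with $\Delta=0$, $k_0=1$,
$L=K_X$, and $t=2n+1/2$. Hence every point is cut out by $tK_X$, and Proposition \ref{ps-3} applies with $m_0=2n+2$.
\end{proof}

\section{Appendix: A Remark on Integral Classes}\label{integral}

Here we prove the fact about denominators used in Lemma \ref{deg-5}. We keep the notation of its proof. The classes
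$h_i$ need not be integral, because a lattice in the adjoint group need not lift to the simply connected one.

\begin{Lem}\label{integral-1} For every $i$ and every $k\ge 1$, there is a positive integer $N\le 4^kp_i$ such that
$Nh_i^k$ lies in the image of $H^{2k}(X_0, \mathbb Z)$.
\end{Lem}
\begin{proof} Write $p=p_i$ and $h=h_i$. The canonical bundle of the compact dual of $\cD_i$ is $\mathcal O(-p)$, where
$\mathcal O(1)$ is homogeneous for the simply connected complex group. If this group is not of type $A$, then its center
has order $z\le 4$. The center acts trivially on $\mathcal O(-z)$, which therefore descends to a line bundle on $X_0$
with class $zh$. We take $N=z^k$.

In type $A$, the compact dual is the Grassmannian of $a$--planes in $\bbC^p$. Let $\mathcal S$ be its tautological
subbundle. The fundamental group of $X_0$ acts on $\bbP^{p-1}$ through $PGL_p(\bbC)$. Let
$\pi: \mathcal P\longrightarrow X_0$ be the resulting flat bundle of projective spaces, let $T_\pi$ be its vertical
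tangent bundle, and put $\zeta=c_1(T_\pi)/p$. In rational cohomology, $\mathcal P$ satisfies the formulas for the
projectivization of a vector bundle of rank $p$ with trivial determinant. The Chern classes in these formulas vanish by
flatness. Hence $\zeta^p=0$ and $c_{p-1}(T_\pi)=p\zeta^{p-1}$.

Scalars act trivially on $\operatorname{Hom}(\mathcal O_{\bbP^{p-1}}(-1), \mathcal S)$. So, this bundle descends to a
bundle $\mathcal E$ on $\mathcal P$, and $c_1(\mathcal E)=\pi^*h+a\zeta$. Therefore the class
$$
\pi_*\left(c_{p-1}(T_\pi)\, c_1(\mathcal E)^k\right)=p\, h^k
$$
is integral. We take $N=p$.
\end{proof}

\end{document}
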